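\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fid}{\mathfrak{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{Learning Arbitrary Gaussian Mixtures from Quantum Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mixture of $k$ Gaussians in $\R^d$ can be estimated from polynomially many samples.
For unrestricted covariances, however, all known algorithms need time $d^{\Omega(k)}$.
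This is unavoidable for statistical query algorithms, and lattice problems give further evidence of hardness.

We show that the barrier disappears when the data are quantum samples, that is, copies of the state $\sqrt p$
associated with the density $p$. Every mixture of $k$ Gaussians can be learned to total variation distance $\eps$ from
$(dk/\eps)^{O(\log^6(2k/\eps))}$ quantum samples, in time polynomial in this number and in the bit length of the parameters.
No separation, minimal weight, or bound on the condition numbers beyond their bit length is assumed.
The output is a classical density which can be evaluated and sampled.

The main tool is an algorithm which, for an arbitrary state having fidelity $\tau$ with some Gaussian state,
finds a Gaussian state of fidelity $(d/\tau)^{-O(\log^6(2/\tau))}$ in quasi-polynomial time.
As a second application we learn superpositions of Gaussian states with polynomially bounded coefficient sum and energy
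in quasi-polynomial time.
\end{abstract}

\begin{center}
{\it Keywords:} Gaussian Mixtures, Density Estimation, Quantum Samples, Agnostic Tomography,\\ Wave Packets, Greedy Approximation.
\end{center}

{\it MSC2020 Subject Classification:} 68Q32, 68Q12, 62G07, 81P18.

\section{Introduction}

In high-dimensional statistics, having enough data often does not mean being able to use them.
Many models are determined by a modest number of samples, while every known way of extracting the model takes exponential time.
Such a gap may belong to the model itself, or it may be caused by the form in which the data are presented.
This article examines the alternative for Gaussian mixtures, when independent random samples are replaced by their coherent superposition.

\subsection{Learning of Gaussian Mixtures}

Consider a density $p=\sum_{j=1}^k w_j\,\cN(\nu_j,\Sigma_j)$ on $\R^d$ with unknown weights, means and covariances.
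The task of density estimation is to produce a density within total variation distance $\eps$ of $p$.
Up to logarithmic factors, $kd^2/\eps^2$ samples suffice \cite{ABHLMP}.
For fixed $k$ there are also polynomial-time algorithms \cite{MV,BS}, even in the presence of outliers \cite{BDJKKV},
but the exponent of $d$ grows at least linearly with $k$.

Faster methods are known under structural assumptions.
Mixtures with identity covariances were learned in quasi-polynomial time in \cite{DK}, and a polynomial bound appears in the recent preprint \cite{TH}.
For well-conditioned covariances see \cite{CKS}.

For the general problem there are strong obstructions.
Diakonikolas, Kane and Stewart \cite{DKS17} proved a lower bound $d^{\Omega(k)}$ for statistical query algorithms.
Bruna, Regev, Song and Tang \cite{BRST} showed that a polynomial-time density estimator would give quantum polynomial-time algorithms for worst-case lattice problems.
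Under subexponential hardness of learning with errors, polylogarithmically many components already rule out polynomial time \cite{GVV}.
In all these examples the components are thin in a hidden direction, which low-order moments do not reveal.

\subsection{Quantum Samples and Gaussian States}

A quantum sample of $p$ is a copy of the unit vector $\psi=\sqrt p\in L^2(\R^d)$, or of its discretization $\sum_x\sqrt{p(x)}\,|x\rangle$ \cite{BJ,AT}.
Measuring its position gives an ordinary sample. Other measurements also reach the Fourier transform of $\psi$, where thin directions become long ones.
Quantum samples are known to make DNF formulas \cite{BJ} and learning with errors \cite{GKZ} tractable.
Their power for learning distributions was left as a question by Sweke, Seifert, Hangleiter and Eisert \cite{SSHE},
and a separation relative to an oracle was obtained in \cite{Chen}.
The quantum algorithm for Gaussian mixtures in \cite{KLP} concerns a different task, the acceleration of expectation-maximization on a stored data set.

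The square root of a single normal density is a Gaussian state.
Such states can be learned efficiently, as can states which are non-Gaussian in only a few modes \cite{Mele}.
The square root of a mixture may be non-Gaussian in all modes, and its best fidelity with a Gaussian state may be of order $1/k$.
The work closest to ours in this regime is that of Arulandu, Chen, Chen, Li and Ma \cite{ACCLM}.
They find a Gaussian state whose fidelity with an arbitrary state is optimal up to $\eps$, in time $(d+1)^{\mathrm{poly}(1/\eps)}$
with a mild dependence on the energy. They also show that time $\mathrm{poly}(d,1/\eps)$ is impossible unless $\mathrm{NP}\subseteq\mathrm{BQP}$.
At fidelity $1/k$ their bound is again exponential in $k$.

A second difficulty is the square root itself.
When the components overlap, $\sqrt p$ is not a linear combination of their square roots,
so methods for short superpositions, such as \cite{AD}, do not apply directly.

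\subsection{Outline and Contribution}

Section~\ref{sec:dict} collects facts about Gaussian states and fixes the model of computation.

In Section~\ref{sec:weak} we prove Theorem~\ref{thm:weak}. If a state has fidelity $\tau$ with some Gaussian state,
then a Gaussian state of fidelity $(d/\tau)^{-O(\log^6(2/\tau))}$ can be found in quasi-polynomial time.
We give up the near-optimality of \cite{ACCLM}, and in exchange the exponent drops from a power of $1/\tau$ to a power of $\log(1/\tau)$.
The result is a continuous counterpart of the quadratic Goldreich--Levin theorem \cite{TW}.

Section~\ref{sec:mix} contains the main result, Theorem~\ref{thm:main}.
An arbitrary mixture of $k$ Gaussians, with parameters of bit length $b$, can be learned from quantum samples in time
\[
(dk/\eps)^{O(\log^6(2k/\eps))}\,b^{O(1)} ,
\]
and the number of samples does not depend on $b$.
Only copies of $\sqrt p$ are used, not a circuit preparing them.
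To our knowledge, no earlier algorithm for this problem, with either kind of samples, had an exponent sublinear in $k$.

Several ideas are borrowed.
Repeated unsqueezing is used in \cite{BMEM}, and its combination with robust statistics and a photon number cutoff in \cite{ACCLM}.
Subsection~\ref{ssec:coarse} adapts the stabilizer bootstrapping of Chen, Gong, Ye and Zhang \cite{CGYZ},
who also derive anticoncentration from maximality of the fidelity.
Outlier filters come from \cite{DKKLMS}, their higher-degree and covariance versions from \cite{DKS18,DKLPP},
and rounding with products of random linear forms from \cite{BKS}.
Boosting of weak learners for quantum states is developed in \cite{AD},
and our treatment of the square root is related to that of monotone link functions in \cite{KKKS}.
The steps specific to the present problem are mainly Lemmas~\ref{lem:spread}, \ref{lem:direction} and~\ref{lem:detect}.

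Section~\ref{sec:disc} discusses the result and extends it to superpositions of Gaussian states.
The passage from continuous variables to qubits is carried out in the appendix.

\subsection{Notation}

Inner products are antilinear in the first argument.
We write $\|\cdot\|$ for the $L^2$ norm and the operator norm, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_F$ for the Frobenius norm of matrices and tensors.
A state is a positive operator $\rho$ of trace one on $L^2(\R^d)$, and $\bar\rho$ is the state with complex conjugate kernel.
Unit vectors are identified with the corresponding pure states. Each coordinate of $\R^d$ is called a mode.
Constants in $O(\cdot)$ are absolute. For $0<\tau\le\frac12$ we abbreviate
\[
Q(d,\tau):=(d/\tau)^{\log^6(2/\tau)} .
\]
We use twice the identity
\begin{equation}\label{eq:cauchy}
e^{-|v|}=\E\, e^{i\omega v},\qquad v\in\R,\quad \omega\text{ a standard Cauchy variable}.
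\end{equation}

\section{The Dictionary: Gaussian States}\label{sec:dict}

The facts recalled in this section can be found in \cite{Folland,Serafini}.

\subsection{Phase Space Description}

Let $X$ be the position operator, $D=-i\nabla$, and $Z=(X,D)$. Let $J$ be the standard symplectic matrix of size $2d$.
The energy of a state is $\cE(\rho):=\tr(\rho|Z|^2)\ge d$. For a vector we put $\cE(f):=\||x|f\|^2+\|\nabla f\|^2$.

The set $\cG$ of \emph{Gaussian states} consists of the unit vectors $e^{P}$, where $P$ is a complex quadratic polynomial.
Up to a phase, $g\in\cG$ is determined by a vector $m\in\R^{2d}$ and a positive definite matrix $\Gamma$ with
\begin{equation}\label{eq:pure}
J^T\Gamma J=\Gamma^{-1}.
\end{equation}
In the state $g$, the observable $v\cdot Z$ has law $\cN(v\cdot m,\frac12v^T\Gamma v)$.
By \eqref{eq:pure}, the eigenvalues of $\Gamma$ come in pairs $\lambda,\lambda^{-1}$.
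For every symplectic matrix $S$ and $a\in\R^{2d}$ there is a \emph{Gaussian unitary} which permutes $\cG$ by
$(m,\Gamma)\mapsto(Sm+a,S\Gamma S^T)$.

The coherent states $e_z(x)=\pi^{-d/4}\exp(-\frac12|x-z'|^2+iz''\cdot x)$, $z=(z',z'')$, have parameters $(z,I)$. The state $e_0$ is the vacuum.
We measure the distance from the vacuum by
\[
\cR(g):=\|\Gamma-I\|_F+|m|^2 .
\]
The transform $\cV f(z):=(2\pi)^{-d/2}\langle e_z,f\rangle$ is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$.
By Gaussian integration, both $\cV$ and $\cV^*$ map multiples of Gaussian states to multiples of Gaussian states.
So do partial inner products with Gaussian states.

We need two measurements. The \emph{heterodyne measurement} of $\rho$ has outcome density $(2\pi)^{-d}\langle e_z,\rho e_z\rangle$.
For $g\in\cG$ this is
\begin{equation}\label{eq:het}
|\cV g|^2=\cN(m,\Sigma),\qquad \Sigma:=\tfrac12(\Gamma+I).
\end{equation}
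The \emph{Bell measurement} on two registers measures $(X^{(1)}-X^{(2)},D^{(1)}+D^{(2)})$. On $g\otimes\bar g$ its law is $\cN(0,\Gamma)$.

The \emph{Gaussian fidelity} of $\rho$ is $\fid(\rho):=\sup_{g\in\cG}\langle g,\rho g\rangle$.

\begin{lemma}\label{lem:overlap}
Let $g\in\cG$ and $\langle g,\rho g\rangle\ge\tau$, where $0<\tau\le\frac12$.
\begin{enumerate}
\item[(i)] If a measurement has outcome densities $\mu$ on $\rho$ and $\mu_g$ on $g$, then $\int\min(\mu,\mu_g)\ge\tau/2$.
\item[(ii)] If $\cE(\rho)\le E$, then $\cE(g)$ and $\cR(g)$ are at most $(E/\tau)^{O(1)}$. In particular, $\fid(\rho)$ is attained.
\end{enumerate}
\end{lemma}

\begin{proof}
For every measurable set $B$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:minmax}
\Big(\int_B\sqrt{\mu\mu_g}\Big)^2\le2\int_B\min(\mu,\mu_g).
\end{equation}
Measurements do not decrease fidelity, so $\int\sqrt{\mu\mu_g}\ge\sqrt\tau$. This proves (i).

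For (ii), let $|v|=1$ and $a=2\sqrt{E/\tau}$. The event $|v\cdot Z|>a$ has probability at most $\tau/4$ in $\rho$.
By (i), its complement has probability at least $\tau/4$ in $g$.
If $\sigma^2$ is the variance in $g$, the bound on the normal density gives $\sigma\le4a/\tau$,
and Chebyshev's inequality gives $|v\cdot m|\le a+2\sigma/\sqrt\tau$.
Since $d\le E$, the bounds follow. Attainment follows by compactness.
\end{proof}

\subsection{Operations and Their Cost}\label{ssec:model}

Our algorithms consist of a classical controller which repeatedly runs quantum circuits on at most two copies of the input.
For the controller we adopt the usual convention of the literature on mixtures:
real arithmetic, elementary functions, standard random variables and matrix decompositions are exact and have polynomial cost.

A circuit may adjoin qubits and vacuum modes. It applies a sequence of the following contractions, possibly controlled by qubits,
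and then measures qubits and positions.
\begin{enumerate}
\item[(a)] Gates and projections on one or two qubits.
\item[(b)] The Fourier transform of a mode, and the projection of a mode onto the vacuum.
\item[(c)] Multiplication by an efficiently computable function $F$ of the positions with $|F|\le1$ and $|\nabla F(x)|\le\Lambda(1+|x|)$.
Its cost includes the evaluation of $F$ and $\log(2+\Lambda)$.
\end{enumerate}
A contraction $K$ applied to a unit vector $f$ succeeds with probability $\|Kf\|^2$, and failure is reported.
Proposition~\ref{prop:qubits} shows that such circuits can be run on qubits with polynomial overhead.

By the Euler decomposition, a Gaussian unitary is a product of Fourier transforms and quadratic phases,
at a cost polynomial in $d$ and $\log(2+\|S\|+|a|)$. Its global phase can be computed by applying it to $e_0$.
Hence the measurements above, the measurement of $v\cdot Z$, and the operators $f\mapsto\langle g',f\rangle g$ for $g,g'\in\cG$ are available.
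A convex combination $\sum c_lK_l$ of available contractions is also available:
prepare $\sum\sqrt{c_l}\,|l\rangle$, apply $K_l$ controlled by $l$, and project back \cite{CW}.

Every subroutine is aborted when it exceeds the resources, or the size of parameters, that its analysis allows.
The resource bounds therefore hold on all inputs.

\section{Gaussian Approximation of General States}\label{sec:weak}

The result of this section applies to arbitrary mixed states.

\begin{theorem}\label{thm:weak}
Let $0<\tau\le\frac12$ and $E$ be given, and put $Q=Q(d,\tau)$. Let $\rho$ be a state with $\cE(\rho)\le E$ and $\fid(\rho)\ge\tau$.
With probability at least $0.99$, one can find $g'\in\cG$ with $\langle g',\rho g'\rangle\ge Q^{-O(1)}$
\begin{enumerate}
\item[(i)] from copies of $\rho$, in time $(E/\tau)^{O(\log^6(2/\tau))}$;
\item[(ii)] from $Q^{O(1)}$ copies of $\rho$ and $\bar\rho$, in time $(Q\log(2E))^{O(1)}$.
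\end{enumerate}
\end{theorem}

Throughout the section, $g$ denotes a fixed \emph{maximizer} of $\langle g,\rho g\rangle$ over $\cG$, with parameters $(m,\Gamma)$.
For a Gaussian unitary $U$, the state $Ug$ is then a maximizer for $U\rho U^*$. We set
\begin{equation}\label{eq:const}
\theta:=\frac1{4000},\qquad \alpha:=\frac{\tau}{288}\Big(\frac\theta6\Big)^4,\qquad R_0:=\frac{25000\,t^3}{\theta^2},
\end{equation}
where $t$ is the smallest even integer with $2^t\ge12/\alpha$. Thus $t=O(\log(2/\tau))$.

The proof moves $g$ towards the vacuum in three stages. Each stage succeeds only with small probability, and the whole procedure is repeated.

\begin{prop}\label{prop:coarse}
From $(d/\tau)^{O(1)}$ copies of $\rho$ and $\bar\rho$, in time $(d\log(2E)/\tau)^{O(1)}$, one can compute a Gaussian unitary $U$ such that
$\cR(Ug)\le(d/\tau)^{O(1)}$ with probability at least $(d/\tau)^{-O(t)}$.
\end{prop}

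\begin{prop}\label{prop:half}
Let $R\ge R_0$ be given with $\cR(g)\le R$. From $(2d)^{O(t)}$ copies of $\rho$, in time polynomial in this number and in $\log R$,
one can compute a Gaussian unitary $U$ such that $\cR(Ug)\le R/2$ with probability at least $e^{-O(t^6)}$.
\end{prop}

\begin{prop}\label{prop:last}
Let $\cR(g)\le R_0$ and $z\sim\cN(0,I/d)$. There is $\eta_0=(2d)^{-O(t^6)}$ such that $\langle e_z,\rho e_z\rangle\ge\eta_0$ with probability at least $\eta_0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
In case (i), Lemma~\ref{lem:overlap} gives $\cR(g)\le R_1:=(E/\tau)^{O(1)}$.
In case (ii), we first apply Proposition~\ref{prop:coarse} and take $R_1:=(d/\tau)^{O(1)}$.
After $O(\log R_1)$ applications of Proposition~\ref{prop:half}, the product $U$ of the unitaries found satisfies $\cR(Ug)\le R_0$.
These applications all succeed with probability at least $R_1^{-O(t^6)}$.
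Proposition~\ref{prop:last}, applied to $U\rho U^*$, yields a candidate $U^*e_z$.

Altogether the candidate has fidelity at least $\eta_0$, with probability $(E/\tau)^{-O(t^6)}$ in case (i) and $(d/\tau)^{-O(t^6)}$ in case (ii).
We repeat the procedure correspondingly often, estimate the fidelity of each candidate up to $\eta_0/4$ by projecting copies of $\rho$ onto it, and keep the best one.
\end{proof}

\subsection{Coarse Localization}\label{ssec:coarse}

We first remove the dependence on the energy.
Bell samples suggest observables which are concentrated in $g$.
If they are also concentrated in $\rho$, they nearly commute, and this locates $g$. Otherwise one of them can be used to increase the fidelity.

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
Put $A:=8d/\tau^2$, $\lambda:=(\tau^2/8)^3$, $N:=\lceil40A^2/\lambda^2\rceil$ and $L:=200\sqrt{A/\tau}$.
Starting from $\rho_0=\rho$, we describe a stage acting on a state $\rho_j$ with $\tau_j:=\langle g,\rho_jg\rangle\ge\tau$.

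\emph{Sampling.} Draw $N$ Bell samples from $\rho_j\otimes\bar\rho_j$. Call a sample $z$ \emph{regular} if $y=\Gamma^{-1/2}z$ satisfies $|y|^2\le A$.
We claim that with probability at least $0.9$,
\begin{equation}\label{eq:span}
\sum_{z\text{ regular}}zz^T\succeq\Gamma .
\end{equation}
Let $\mu$ be the density of the samples and $\mu_g=\cN(0,\Gamma)$. For the analysis, mark each regular sample with probability $\min(\mu,\mu_g)/\mu$.
The fidelity of $\rho_j\otimes\bar\rho_j$ with $g\otimes\bar g$ is at least $\tau^2$.
By Lemma~\ref{lem:overlap}(i) and Markov's inequality, a sample is marked with probability at least $\tau^2/4$.
For a unit vector $v$, the probability that it is marked and $|v\cdot y|\le\tau^2/8$ is at most $\tau^2/8$.
Hence $\E[1_{\rm marked}\,yy^T]\succeq\lambda I$.
With probability $0.9$, the sum of these $N$ matrices is within $A\sqrt{10N}\le N\lambda/2$ of its mean in Frobenius norm.
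As $N\lambda/2\ge1$, this proves \eqref{eq:span}.

\emph{Testing.} Regular samples have norm at most $(E/\tau)^{O(1)}$, and we discard larger samples. For the others let $Y_z:=(Jz)\cdot Z$.
From $O(\log N)$ measurements of $Y_z$ in $\rho_j$ we estimate $\sup_a\Prob(|Y_z-a|\le L)$ up to $0.02$, using the Dvoretzky--Kiefer--Wolfowitz inequality.
We \emph{accept} $z$ if the estimate exceeds $0.925$. All estimates are correct with probability $0.9$.
The algorithm now chooses one of the following two actions by a fair coin.

\emph{Action 1, appropriate if all regular samples are accepted.}
Let $z,z'$ be accepted and $\omega:=|z^TJz'|\neq0$.
There are spectral projections $P,P'$ of $Y_z,Y_{z'}$, belonging to intervals of length $2L$, with probabilities at least $0.9$ in $\rho_j$.
Thus $1.8\le\|P+P'\|\le1+\|PP'\|$.
The pair $(Y_z,Y_{z'}/\omega)$ is unitarily equivalent to $(X_1,\pm D_1)$.
The Hilbert--Schmidt bound in this one mode gives $\|PP'\|^2\le4L^2/(2\pi\omega)$. Consequently $\omega\le L^2$.

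Let $M:=\sum_{z\text{ accepted}}zz^T$, so that $M\succeq\Gamma$ by \eqref{eq:span}.
By Williamson's theorem there is a symplectic $S$ with $SMS^T=\mathrm{diag}(\sigma_1,\dots,\sigma_d,\sigma_1,\dots,\sigma_d)$, and
\[
2\sum_l\sigma_l^2=\tr(MJMJ^T)=\sum_{z,z'}(z^TJz')^2\le N^2L^4 .
\]
Hence $S\Gamma S^T\preceq NL^2I$. This also gives $\|S\|^2\le NL^2\|\Gamma\|=(E/\tau)^{O(1)}$.
Apply the unitary of $S$ to a copy of $\rho$, and let $a$ be a heterodyne outcome.
By Lemma~\ref{lem:overlap}(i) and Markov's inequality, $|a-Sm|^2\le8dNL^2/\tau$ with probability at least $\tau/4$.
We stop and output the unitary belonging to $(S,-a)$.

\emph{Action 2, appropriate if some regular sample is not accepted.}
Choose a sample $z$ at random. With probability at least $1/N$ it is regular and not accepted.
By \eqref{eq:pure}, the variance of $Y_z$ in $g$ is $\frac12z^T\Gamma^{-1}z\le A/2$.
Measure $Y_z$ on one copy of $\rho_j$. With probability at least $\tau/4$, the outcome $a$ is within $\sqrt{2A/\tau}$ of the mean of $Y_z$ in $g$.

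Let $K:=f((Y_z-a)/L)$, where $f(v)=\min(1,(2-2|v|)_+)$. Then $\tr(K\rho_jK)\le0.95$, because $z$ is not accepted.
Chebyshev's inequality gives $\|Kg-g\|\le\sqrt\tau/100$. Therefore
\[
\langle g,K\rho_jKg\rangle\ge(\sqrt{\tau_j}-\sqrt\tau/100)^2\ge0.98\,\tau_j .
\]
The normalization $\rho_{j+1}$ of $K\rho_jK$ satisfies $\tau_{j+1}\ge1.03\,\tau_j$, and we pass to the next stage.

\emph{Conclusion.} Along a successful run $1.03^j\tau\le1$, so there are $O(t)$ stages.
Each succeeds with probability at least a constant times $\tau/N$.
A copy of $\rho$ passes the first $j$ operators $K$ with probability at least $0.98^j\tau\ge\tau^2$.
Copies of $\bar\rho_j$ are obtained from $\bar\rho$ with the conjugate operators. This gives the stated cost.
\end{proof}

\subsection{Heterodyne Statistics of a Maximizer}

From now on, $\mu$ and $\mu_g=\cN(m,\Sigma)$ are the heterodyne densities of $\rho$ and $g$.
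Their common part has mass at least $\tau/2$. For a general $g$ of fidelity $\tau$, this part might occupy a small and atypical portion of $\mu_g$.
Maximality excludes this.

\begin{lemma}\label{lem:spread}
Let $u$ be a real polynomial of degree at most two with mean $\bar u$ and variance at most $\sigma^2$ under $\mu_g$, where $\sigma>0$. For $0<\vartheta\le1$,
\[
\int_{\{u>\bar u-\vartheta\sigma\}}\min(\mu,\mu_g)\ge\frac{\tau\vartheta^4}{288}.
\]
\end{lemma}

\begin{proof}
We may assume $\bar u=0$ and $\sigma=1$. Let $\tau_*:=\langle g,\rho g\rangle$ and $\phi:=\rho g/\sqrt{\tau_*}$.
By the Cauchy--Schwarz inequality, $|\langle f,\phi\rangle|^2\le\langle f,\rho f\rangle$ for all $f$. Hence $|\cV\phi|^2\le\mu$, and by maximality
\begin{equation}\label{eq:max}
|\langle f,\phi\rangle|\le\sqrt{\tau_*}\,\|f\|\qquad\text{for all multiples $f$ of Gaussian states.}
\end{equation}
The complex measure $d\nu:=\overline{\cV g}\,\cV\phi\,dz$ has integral $\langle g,\phi\rangle=\sqrt{\tau_*}$, and $d|\nu|\le\sqrt{\mu\mu_g}\,dz$.

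In suitable standard normal coordinates, $u=\sum_j\lambda_j(y_j^2-1)+b_jy_j$ with $\sum_j(2\lambda_j^2+b_j^2)\le1$. For $|r|\le\frac14$ we obtain
\[
\log\E_{\mu_g}e^{ru}=\sum_j\Big(-r\lambda_j-\tfrac12\log(1-2r\lambda_j)+\frac{r^2b_j^2}{2(1-2r\lambda_j)}\Big)\le r^2 .
\]
Let $s:=\vartheta/8$ and $\omega\in\R$. The function $e^{-(s+i\omega)u}\,\cV g$ is the exponential of a quadratic polynomial and has norm at most $e^{2s^2}$.
Its image under $\cV^*$ is admissible in \eqref{eq:max}, and so
\[
\Big|\int e^{(-s+i\omega)u}\,d\nu\Big|\le\sqrt{\tau_*}\,e^{2s^2}.
\]
Now let $\chi(v):=e^{-s(v+\vartheta)}e^{-s|v+\vartheta|}$. Averaging with \eqref{eq:cauchy} gives
\[
\Big|\int\chi(u)\,d\nu\Big|\le\sqrt{\tau_*}\,e^{-s\vartheta+2s^2}=\sqrt{\tau_*}\,e^{-3\vartheta^2/32}.
\]
Since $0\le\chi\le1$, and $\chi(v)=1$ for $v\le-\vartheta$, it follows that
\[
|\nu|(\{u>-\vartheta\})\ge\Big|\int(1-\chi(u))\,d\nu\Big|\ge\sqrt{\tau_*}\,\vartheta^2/12 .
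\]
An application of \eqref{eq:minmax} finishes the proof.
\end{proof}

Let $\gamma$ be the standard normal law on $\R^{2d}$, and let $\|P\|_q$ be the norm in $L^q(\gamma)$.
We use the hypercontractive inequality $\|P\|_q\le(q-1)^{j/2}\|P\|_2$ for $q\ge2$ and polynomials of degree at most $j$ \cite{Janson}.

\begin{lemma}\label{lem:poly}
Let $R\ge1$ and $\cR(g)\le R$. Every real polynomial $P$ of degree at most $j$ satisfies
\[
\E_{\mu_g}P^2\le2(6R)^j\|P\|_2^2,\qquad \E_{\mu_g}P^4\le2(14R)^{2j}\|P\|_2^4 .
\]
\end{lemma}

\begin{proof}
Put $r:=(2R)^{-1/2}$, $a:=rm$ and $B:=r^2(\Sigma-I)$. Then $|a|^2\le\frac12$ and $\|B\|_F\le\frac14$.
The density $f$ of $\cN(a,I+B)$ with respect to $\gamma$ satisfies
\[
\|f\|_2^2=\det(I-B^2)^{-1/2}\exp\big(a^T(I-B)^{-1}a\big)\le4 .
\]
The Mehler operator $O_rP(z)=\E_{y\sim\gamma}P(rz+\sqrt{1-r^2}\,y)$ multiplies Hermite polynomials of degree $l$ by $r^l$. Therefore
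\[
|\E_{\mu_g}P|=|\E_\gamma[f\,O_r^{-1}P]|\le2(2R)^{j/2}\|P\|_2 .
\]
Apply this to $P^2$ and $P^4$, and use hypercontractivity with $q=4$ and $q=8$.
\end{proof}

\subsection{Finding a Correlated Matrix}

Our aim is to estimate
\[
M:=\E_{\mu_g}[zz^T]-I=\tfrac12(\Gamma-I)+mm^T,\qquad \|M\|_F\le\cR(g).
\]
The relevant samples form a fraction of only $\alpha$. We therefore work with $t$-th powers, for which the loss $\alpha^{1/t}$ is a constant.
A matrix is then extracted from a tensor by the following lemma.

\begin{lemma}\label{lem:contract}
Let $T\ne0$ be a symmetric $t$-linear form on a Euclidean space, and let $a$ be a unit vector with $T(a,\dots,a)\ge\beta^t\|T\|_F$, where $0<\beta\le1$.
Let $y:=T(v_1,\dots,v_{t-1},\cdot)$ for independent standard normal vectors $v_i$. Then
\[
\Prob\Big(|\langle y,a\rangle|>\frac{\beta}{2\sqrt t}\,|y|\Big)\ge9^{-t}e^{-6t/\beta^2}.
\]
\end{lemma}

\begin{proof}
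Let $L:=1/\beta$, and let $\Prob'$ be the law under which the $v_i$ are independent with covariance $I+(L^2-1)aa^T$.
Choose an orthonormal basis with first vector $a$. Let $\omega_j$ be the sum of squares of those entries of $T$ which have exactly $j$ indices equal to $1$.
By assumption $L^{2t}\omega_t\ge\omega_0$. For $Y:=\langle y,a\rangle$, symmetry gives
\[
\E'Y^2=\sum_{j\ge1}\frac jtL^{2j-2}\omega_j,\qquad
\E'|y|^2\le\sum_{j\ge0}L^{2j}\omega_j\le2\sum_{j\ge1}L^{2j}\omega_j\le2tL^2\,\E'Y^2 .
\]
The event $\mathcal A$ in the statement thus satisfies $\E'[Y^21_{\mathcal A}]\ge\frac12\E'Y^2$.
By hypercontractivity $\E'Y^4\le9^{t-1}(\E'Y^2)^2$, and the Cauchy--Schwarz inequality yields $\Prob'(\mathcal A)\ge2\cdot9^{-t}$.

Let $W:=\sum_i\langle v_i,a\rangle^2$. Then $\Prob'(W>12tL^2)\le2^{t/2}e^{-3t}\le9^{-t}$ and $d\Prob/d\Prob'\ge e^{-W/2}$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:direction}
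Let $R\ge R_0$ be given with $\cR(g)\le R$. From $(2d)^{O(t)}$ heterodyne samples one can compute, in time $(2d)^{O(t)}$, a random symmetric matrix $V$ with the following property.
For every fixed symmetric $A$ with $\|A\|_F=1$ and $\tr(AM)\ge\theta R$,
\[
\Prob\big(|\tr(AV)|>\kappa\|V\|_F\big)\ge e^{-O(t^3)},\qquad \kappa:=\frac{\theta}{136\,t^{3/2}} .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: marked samples.} Draw $N:=100(6d+3)^{4t}$ samples $z_i$ from $\mu$. Put $u(z):=z^TAz-\tr A$.
Under $\mu_g$ its mean is $\tr(AM)\ge\theta R$. Since $\|\Sigma\|\le R$, its variance is
\[
2\|\Sigma^{1/2}A\Sigma^{1/2}\|_F^2+4m^TA\Sigma Am\le6R^2 .
\]
For the analysis, mark each sample satisfying $u(z_i)>\theta R/2$ with probability $\min(\mu,\mu_g)/\mu$, and let $G$ be the set of marked indices.
By Lemma~\ref{lem:spread} with $\sigma=3R$ and $\vartheta=\theta/6$, a sample is marked with probability at least $\alpha$.
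We claim that with probability at least $\frac12$ we have $|G|\ge\alpha N/2$ and
\begin{equation}\label{eq:marked}
\frac1N\sum_{i\in G}P(z_i)^2\le3(6R)^j\|P\|_2^2\qquad\text{whenever }\deg P\le j,\ j\in\{t,2t\}.
\end{equation}
The first assertion fails with probability at most $4/(\alpha N)$.
For the second, write the quadratic form in an orthonormal basis of at most $(2d+1)^j$ polynomials.
By Lemma~\ref{lem:poly}, its expectation has norm at most $2(6R)^j$, and each entry has variance at most $2(14R)^{2j}/N$.
So the deviation exceeds $(6R)^j$ in Frobenius norm with probability at most $2(6d+3)^{2j}/N\le0.02$.
This proves the claim, and we condition on it.

\emph{Step 2: filtering.} Start with weights $w_i=1$, and write $\ell(P):=\frac1N\sum_iw_iP(z_i)$.
As long as there are $j\in\{t,2t\}$ and $P$ of degree at most $j$ with $\ell(P^2)>2^t(6R)^j\|P\|_2^2$, replace each positive weight $w_i$ by
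\[
w_i\Big(1-\frac{P(z_i)^2}{\max_{l:\,w_l>0}P(z_l)^2}\Big).
\]
Finding $P$ is an eigenvalue problem. Every step annihilates a weight, so there are at most $N$ steps.
By \eqref{eq:marked}, at most a fraction $3\cdot2^{-t}\le\alpha/4$ of the weight removed in a step comes from $G$.
The total weight removed is at most $N$, so in the end $\sum_{i\in G}w_i\ge\alpha N/4$.
As $t$ is even and $\ell(1)\le1$, the final functional satisfies
\begin{align}
\ell(u^t)&\ge\tfrac\alpha4(\theta R/2)^t\ge3(\theta R/4)^t,\label{eq:lower}\\
|\ell(P)|&\le2^{t/2}(6R)^{j/2}\|P\|_2\qquad\text{whenever }\deg P\le j,\ j\in\{t,2t\}.\label{eq:upper}
\end{align}

\emph{Step 3: the tensor.} With $\Delta$ the Laplacian in $z$, define a symmetric form on symmetric matrices by
\[
T(V_1,\dots,V_t):=\ell\Big(e^{-\Delta/2}\prod_{j=1}^tz^TV_jz\Big).
\]
The operator $e^{-\Delta/2}$ maps monomials to Hermite polynomials. Hence a tensor $W$ of order $2t$ satisfies
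$\|e^{-\Delta/2}\langle W,z^{\otimes2t}\rangle\|_2\le\sqrt{(2t)!}\,\|W\|_F$. By \eqref{eq:upper} and duality,
\begin{equation}\label{eq:Tnorm}
\|T\|_F\le2^{t/2}(6R)^t(2t)^t\le(17Rt)^t .
\end{equation}
Note that this bound does not depend on $d$.

\emph{Step 4: the value at $A$.} Let $H_l:=e^{-\Delta/2}(z^TAz)^l$.
Using $e^{-\Delta/2}P(z)=\E_{y\sim\gamma}P(z+iy)$ in an eigenbasis of $A$, we find for complex $|s|\le\frac14$
\[
\sum_l\frac{s^l}{l!}H_l=\det(I+2sA)^{-1/2}\exp\big(s\,z^TA(I+2sA)^{-1}z\big)=e^{su}\,e^{\Psi(s)},
\]
where
\[
\Psi(s)=-2s^2z^TA^2(I+2sA)^{-1}z+s\tr A-\tfrac12\tr\log(I+2sA).
\]
With $v:=1+|Az|^2$ we have $|\Psi(s)|\le4|s|^2v$. On the circle $|s|=1/(4\sqrt v)$ it follows that $|e^\Psi-1|\le\frac12$.
The Taylor coefficients of $e^\Psi$ therefore satisfy $c_0=1$ and $|c_l|\le\frac12(4\sqrt v)^l$ for $l\ge1$.
Since $H_t=\sum_l\frac{t!}{(t-l)!}c_lu^{t-l}$, we get
\[
|H_t-u^t|\le\tfrac12\sum_{l=1}^t2^{-l}(8t\sqrt v)^l|u|^{t-l}\le\tfrac12u^t+\tfrac12(8t)^tv^{t/2}.
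\]
The polynomial $v^{t/2}$ has degree $t$. Moreover $\|v\|_t\le1+((2t-1)!!)^{1/t}\le2t$, because $\|A\|_F=1$.
By \eqref{eq:upper} with $j=t$, and since $R\ge R_0$,
\[
(8t)^t\ell(v^{t/2})\le(1536\,Rt^3)^{t/2}\le(\theta R/4)^t .
\]
Together with \eqref{eq:lower} this gives $T(A,\dots,A)=\ell(H_t)\ge(\theta R/4)^t$.

In view of \eqref{eq:Tnorm}, Lemma~\ref{lem:contract} applies with $\beta=\theta/(68t)$. We let $V$ be the random contraction defined there.
Neither $A$ nor the marks enter its computation.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:half}}

\begin{proof}
\emph{Estimating $M$.} Draw $n:=\lceil2\kappa^{-2}\log(1/\theta)\rceil=O(t^3)$ independent matrices from Lemma~\ref{lem:direction}.
Let $M_j$ be the component of $M$ orthogonal to the first $j$ of them.
If $\|M_j\|_F>\theta R$, then $A=M_j/\|M_j\|_F$ satisfies $\tr(AM)=\|M_j\|_F>\theta R$.
With conditional probability $e^{-O(t^3)}$, the next matrix then gives $\|M_{j+1}\|_F^2\le(1-\kappa^2)\|M_j\|_F^2$.
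Hence $\|M_n\|_F\le\theta R$ with probability $e^{-O(t^6)}$.

Choose $\widehat M$ uniformly from the ball of radius $2R$ in the span of the $n$ matrices.
With probability at least $(\theta/2)^n$ it lies within $\theta R$ of $M-M_n$. Altogether,
\begin{equation}\label{eq:Mhat}
\Prob\big(\|\widehat M-M\|_F\le2\theta R\big)\ge e^{-O(t^6)} .
\end{equation}

\emph{Separating $m$ and $\Gamma$.} Adjoin one mode in the coherent state $e_a$, $a=(\sqrt R,0)$.
The partial inner product of $e_a$ with a Gaussian state is a Gaussian multiple of norm at most one.
So $g\otimes e_a$ is a maximizer for the enlarged state, and $\cR(g\otimes e_a)\le2R$.
Its matrix $M$ contains the blocks $\frac12(\Gamma-I)+mm^T$ and $\sqrt R\,m$.
We apply \eqref{eq:Mhat} to the enlarged state with $2R$ in place of $R$, and put $\eta:=4\theta=10^{-3}$.
The second block gives $\widehat m$ with $|\widehat m-m|\le\eta\sqrt R$, and hence $\|\widehat m\widehat m^T-mm^T\|_F\le3\eta R$.
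The first block then gives a symmetric $\widetilde\Gamma$ with $\|\widetilde\Gamma-\Gamma\|_F\le8\eta R$.

To restore \eqref{eq:pure}, let $f(x):=x+\sqrt{1+x^2}$ and
\[
\widehat\Gamma:=f\big(\tfrac12(\widetilde\Gamma-J^T\widetilde\Gamma J)\big).
\]
Since $f(-x)=1/f(x)$, this positive matrix satisfies \eqref{eq:pure}. The same formula applied to $\Gamma$ returns $\Gamma$.
A $2$-Lipschitz function is $2$-Lipschitz on symmetric matrices in the Frobenius norm, so $\|\widehat\Gamma-\Gamma\|_F\le16\eta R$.

\emph{The update.} Clip the eigenvalues of $\widehat\Gamma$ to $[\frac14,4]$, and let $S$ be the inverse square root of the result.
Clipping commutes with inversion, so $S$ is symplectic. Also $\|S\|\le2$.
A pair of eigenvalues $\lambda^{\pm1}$ of $\widehat\Gamma$, $\lambda\ge1$, becomes the pair $\max(1,\lambda/4)^{\pm1}$ of $S\widehat\Gamma S$.
Both new eigenvalues are within $(\lambda-1)/4$ of $1$. Thus $\|S\widehat\Gamma S-I\|_F^2\le\frac18\|\widehat\Gamma-I\|_F^2$.
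For the unitary $U$ belonging to $(S,-S\widehat m)$ we conclude
\[
\cR(Ug)\le8^{-1/2}(1+16\eta)R+64\eta R+4\eta^2R<R/2 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:last}}

\begin{proof}
Let $\mathbf N:=\frac12(|Z|^2-d)$ be the number operator. Its eigenspaces are spanned by the Hermite functions of a fixed total degree.
The heterodyne law of $|z|^2/2$ is the mixture of the Gamma laws of shape $j+d$, with weights $\Prob(\mathbf N=j)$.
Put $s:=1/R_0$ and $B:=s(\Sigma-I)$, so that $\|B\|_F\le\frac12$. By \eqref{eq:het},
\[
\langle g,(1+s)^{\mathbf N}g\rangle=(1+s)^{-d}\,\E_{\mu_g}\exp\Big(\frac{s|z|^2}{2(1+s)}\Big)
=\det(I-B)^{-1/2}\exp\Big(\frac s2m^T(I-B)^{-1}m\Big).
\]
Pairing the eigenvalues of $\Gamma$ gives $\tr(\Gamma-I)=\sum_{\lambda>1}(\lambda-1)^2/\lambda\le R_0^2$, and so $\tr B\le R_0/2$.
The last expression is therefore at most $\exp(\frac12\tr B+\frac12\|B\|_F^2+1)\le e^{R_0}$.

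Let $K:=\lceil2R_0(R_0+\log(4/\tau))\rceil=O(t^6)$, and let $\Pi$ be the projection onto $\mathbf N\le K$.
Markov's inequality yields $\|g-\Pi g\|^2\le\tau/4$. Hence $\tr(\rho\Pi)\ge\langle\Pi g,\rho\,\Pi g\rangle\ge\tau/4$.
The average of the states $e_z$ over $z\sim\cN(0,I/d)$ is the thermal state $(1+1/d)^{-d}(d+1)^{-\mathbf N}$. Consequently
\[
\E\langle e_z,\rho e_z\rangle\ge\frac{\tau}{4e}(d+1)^{-K}=:2\eta_0 .
\]
Since fidelities are at most one, the assertion follows.
\end{proof}

\section{Mixtures of Gaussians}\label{sec:mix}

We now turn to densities
\begin{equation}\label{eq:mix}
p=\sum_{j=1}^kw_j\,\cN(\nu_j,\Sigma_j),\qquad |\nu_j|\le2^b,\quad 2^{-b}I\preceq\Sigma_j\preceq2^bI,
\end{equation}
with arbitrary positive weights of sum one. The learner knows $d$ and the upper bounds $k$ and $b\ge1$.

\begin{theorem}\label{thm:main}
Let $0<\eps\le\frac12$ and $Q:=(dk/\eps)^{\log^6(2k/\eps)}$.
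There is a quantum algorithm which, for every density \eqref{eq:mix}, uses $Q^{O(1)}$ copies of $\psi=\sqrt p$ and time $(Qb)^{O(1)}$,
and with probability at least $0.9$ outputs a classical description of a density $q$ with
\[
\tfrac12\int|p-q|\le\eps .
\]
From this description, a classical randomized algorithm can sample from $q$, and evaluate $q$ up to relative error $\eps$, in expected time $(Qb)^{O(1)}$.
\end{theorem}

We approximate $\psi$ greedily by positive functions $h$. Put
\[
\xi:=\frac{\eps^4}{64k^{3/2}},\qquad \tau:=\frac{\xi^2}{16},\qquad a_j:=\sqrt{w_j\cN(\nu_j,\Sigma_j)},\qquad g_{j,s}:=\frac{a_j^{1+is}}{\|a_j\|}\quad(s\in\R).
\]
Then $\psi^2=\sum_ja_j^2$, $\sum_j\|a_j\|\le\sqrt k$, $g_{j,s}\in\cG$, and $Q(d,\tau)\le Q^{O(1)}$. We have
$\cE(g_{j,s})=|\nu_j|^2+\tr\Sigma_j+\frac14(1+s^2)\tr\Sigma_j^{-1}$. So we can fix $E=(d2^b/\xi)^{O(1)}$ with
\begin{equation}\label{eq:E}
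\cE(g_{j,s})\le\xi^2E/32\qquad\text{for all $j$ and all }|s|\le1/\xi .
\end{equation}

Since $|\nabla\psi|^2\le\sum_j|\nabla a_j|^2$, we have $\cE(\psi)\le E$. Since $\psi\ge a_j$, we have $\fid(\psi)\ge1/k$.
As $\psi$ is real, Theorem~\ref{thm:weak}(ii) applies to it. Let $g_0$ be the modulus of the resulting state.
This is a positive Gaussian state with $\langle g_0,\psi\rangle\ge Q^{-O(1)}$, and its energy is $(EQ)^{O(1)}$ by Lemma~\ref{lem:overlap}.
Projecting copies of $\psi$ onto $g_0$, we find with probability $0.99$ a number $\kappa_0$ such that
\[
\lambda:=\langle g_0,\psi\rangle/\kappa_0\in[1,2].
\]
The number $\lambda$ is unknown, but it stays fixed. The \emph{residual} of a function $h$ is $r_h:=\psi-\lambda h$.

Let $\eta=Q^{-O(1)}$ be the fidelity guaranteed by Theorem~\ref{thm:weak} for our value of $\tau$. Put $\sigma:=\xi\sqrt\eta/3$ and $\delta:=\sigma^2/120$.
A \emph{hypothesis of length $n$} is a function $h_n$ obtained from $h_0:=g_0/2$ by the recursion
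\begin{equation}\label{eq:rec}
h_l=\big|c_lh_{l-1}+\zeta_l\,g_l\,h_{l-1}^{-is_l}\big|+\delta\big(h_{l-1}+|g_l|\big),
\end{equation}
where $0\le c_l\le1-\delta$, $\zeta_l\in\mathbb C$ with $|\zeta_l|\le2$, $|s_l|\le1/\xi$, and $g_l\in\cG$ has energy $(EQ)^{O(1)}$. By induction,
\begin{equation}\label{eq:dom}
0<h_n\le H:=3\sum_{l=0}^n|g_l| .
\end{equation}
In the next two statements, $h$ is a hypothesis of length $Q^{O(1)}$. The word \emph{efficiently} means with $Q^{O(1)}$ copies of $\psi$ and in time $(Qb)^{O(1)}$.

\begin{lemma}\label{lem:resid}
There is a known $C_h=Q^{O(1)}$ and an efficiently implementable contraction which maps $\psi$ to $r_h/C_h$.
Multiplication by $h^{is}$, $|s|\le1/\xi$, is efficiently implementable as well.
\end{lemma}

\begin{prop}\label{prop:step}
One can efficiently generate a random hypothesis $h'$, one step longer than $h$, such that the following holds.
If $\eps\le\|r_h\|\le2$, then $\|r_{h'}\|\le\|r_h\|-\sigma^2/8$ with probability at least $Q^{-O(1)}$.
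\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with $h=h_0$, for which $\|r_h\|\le2$. In each round we generate $Q^{O(1)}$ candidates $h'$ by Proposition~\ref{prop:step}.
By counting successes of the contraction in Lemma~\ref{lem:resid}, we estimate $\|r_h\|$ and all $\|r_{h'}\|$ up to $\sigma^2/40$.
If the estimate for some candidate is smaller than that for $h$ by at least $3\sigma^2/40$, this candidate replaces $h$. Otherwise we stop.

Each replacement decreases $\|r_h\|$ by at least $\sigma^2/40$, so there are at most $80/\sigma^2=Q^{O(1)}$ replacements.
With sufficiently many repetitions, the following holds with probability $0.99$:
all estimates are correct, and every round with $\|r_h\|\ge\eps$ produces a candidate improving by $\sigma^2/8$.
Such a round leads to a replacement. At termination we therefore have $\|r_h\|<\eps$.

Put $\widehat h:=h/\|h\|$ and $q:=\widehat h^2$. Then
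\[
\tfrac12\int|p-q|\le\tfrac12\|\psi-\widehat h\|\,\|\psi+\widehat h\|=\big(1-\langle\psi,\widehat h\rangle^2\big)^{1/2}\le\|\psi-\lambda h\|<\eps .
\]
Finally, $\|h\|\ge\frac14$, and \eqref{eq:dom} shows that $h^2$ is at most $9(n+1)^2$ times the uniform mixture of the normal densities $|g_l|^2$.
Rejection sampling from this mixture produces samples of $q$. Its acceptance rate gives an estimate of $\|h\|^2$, and $h$ itself is evaluated by \eqref{eq:rec}.
\end{proof}

\subsection{Access to the Residual}

\begin{proof}[Proof of Lemma~\ref{lem:resid}]
Consider the operator
\[
Kf:=f-\frac{\langle g_0,f\rangle}{\kappa_0}\,h=f-\frac3{\kappa_0}\sum_{l=0}^n\frac hH\,\langle g_0,f\rangle\,|g_l| .
\]
It satisfies $K\psi=r_h$. With $C_h:=1+3(n+1)/\kappa_0$, the operator $K/C_h$ is a convex combination of contractions built from Gaussian rank-one operators and the multiplier $h/H$.

It remains to check that $h/H$ and $h^{is}$ are admissible in Subsection~\ref{ssec:model}.
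The energy bound gives $|\nabla\log g_l|\le\Lambda(1+|x|)$ with $\Lambda=(EQ)^{O(1)}$. Since $h_l\ge\delta(h_{l-1}+|g_l|)$, the recursion \eqref{eq:rec} implies, almost everywhere,
\[
|\nabla\log h_l|\le\delta^{-1}\big((1+2/\xi)\,|\nabla\log h_{l-1}|+3\,|\nabla\log g_l|\big).
\]
Hence $|\nabla\log h|\le\Lambda'(1+|x|)$ with $\log\Lambda'=(Qb)^{O(1)}$. The same holds for $H$, and this gives the required gradient bounds.
For the same reason, an additive error in $\log h_{l-1}$ or $\log g_l$ is amplified in $\log h_l$ by a factor $O(1/(\delta\xi))$.
Thus $\log h$, and with it both multipliers, can be computed with $(Qb)^{O(1)}$ additional digits.
\end{proof}

\subsection{Detecting the Error}

We do not know a short expansion of $\psi$ in Gaussian states.
The next lemma replaces it: after multiplication by a known phase, a large residual correlates with a Gaussian state, unless the hypothesis should simply be shrunk.

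Let $s$ be the following random number. With probability $\frac12$ it is $0$.
Otherwise it is a standard Cauchy variable, which is replaced by $0$ if its modulus exceeds $1/\xi$.

\begin{lemma}\label{lem:detect}
Let $h\in L^2(\R^d)$ be positive, $r:=\psi-h$, and $\eps\le\|r\|\le2$. If $\langle r,h\rangle\ge-\xi$, then
\[
\Prob_s\big(\max_j|\langle g_{j,s},h^{is}r\rangle|\ge\xi\big)\ge\xi/2 .
\]
\end{lemma}

\begin{proof}
Write $\beta(s)$ for the maximum, and assume that the claim fails. Then $\beta(0)<\xi$.
For a standard Cauchy variable $\omega$, the events $\{|\omega|>1/\xi\}$ and $\{|\omega|\le1/\xi,\ \beta(\omega)\ge\xi\}$ have probability at most $\xi$ each.
As $\beta\le2$, we get $\E\beta(\omega)\le5\xi$.

By \eqref{eq:cauchy}, the function
\[
F:=\sum_j\min\Big(\frac{a_j^2}h,\,4h\Big)=2\sum_ja_j\,e^{-|\log(a_j/2h)|}=2\sum_j\E\big[a_j^{1-i\omega}(2h)^{i\omega}\big]
\]
satisfies $\int rF\le2\sqrt k\,\E\beta(\omega)\le10\sqrt k\,\xi$.

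Let $\Omega:=\{\psi\le2h\}$. On $\Omega$ we have $F=\psi^2/h$, and hence
\[
r(F-h)=r^2\,\frac{\psi+h}h\ge r^2 .
\]
Outside $\Omega$ we have $r>0$ and $F\ge\min(\psi^2/h,4h)=4h$, so $r(F-h)\ge0$. It follows that
\[
\int_\Omega r^2\le\int rF-\langle r,h\rangle\le11\sqrt k\,\xi .
\]
Outside $\Omega$ we also have $0<r\le\psi\le\Phi:=\sum_ja_j$, where $\|\Phi\|\le\sqrt k$. Therefore
\[
\int_{\Omega^c}r^2\le\int r\Phi-\int_\Omega r\Phi\le\sqrt k\,\beta(0)+(11k^{3/2}\xi)^{1/2}.
\]
Adding both estimates gives $\|r\|^2\le12\sqrt k\,\xi+(11k^{3/2}\xi)^{1/2}<\eps^2$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

\begin{proof}
To keep the energy under control we use the contraction $\cS:=e^{-|D|^2/E}e^{-|X|^2/E}$.
It commutes with complex conjugation, and $\cS^*$ maps Gaussian states to multiples of Gaussian states.
The bounds $|x|e^{-|x|^2/E}\le\sqrt E$, $|\nabla e^{-|x|^2/E}|\le1$ and $1-e^{-v}\le\sqrt v$ give
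\begin{equation}\label{eq:smooth}
\cE(\cS f),\ \cE(\cS^*f)\le5E\|f\|^2,\qquad \|\cS^*f-f\|\le\sqrt{2\cE(f)/E}.
\end{equation}

\emph{The candidate.} Write $r=r_h$. Draw $s$ as above and put $\phi:=h^{is}r$. Since $r$ is real, $\bar\phi=h^{-is}r$.
By Lemma~\ref{lem:resid}, copies of $\cS\phi/\|\cS\phi\|$ and of its conjugate can be produced efficiently, provided that $\|\cS\phi\|\ge\xi/2$.
Run Theorem~\ref{thm:weak}(ii) on them, with the parameter $\tau$ and the energy bound $20E/\xi^2$.
From its output $g'$, compute $g:=\cS^*g'/\|\cS^*g'\|$. If the run is aborted, or if $\cE(g)>20E/\sigma^2$, take $g:=g_0$ instead.
Draw $c\in[0,1-\delta]$ and $\zeta\in\{|\zeta|\le2\}$ uniformly, and define $h'$ by \eqref{eq:rec} with $(c,\zeta,g,s)$.

\emph{An ideal step.} Let $f:=gh^{-is}$, a unit vector. We show that with probability at least $\xi/4$ there are $c_*\in[0,1]$ and $|\zeta_*|\le2$ with
\begin{equation}\label{eq:ideal}
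\|\psi-\lambda(c_*h+\zeta_*f)\|^2\le\|r\|^2-\sigma^2 .
\end{equation}
Note that $\|\lambda h\|\le3$. If $\langle r,\lambda h\rangle<-\xi$, take $c_*=1-\xi/9$ and $\zeta_*=0$.
The left side of \eqref{eq:ideal} is then at most $\|r\|^2-\xi^2/9$, which suffices.

Otherwise we apply Lemma~\ref{lem:detect} to $\lambda h$. With probability at least $\xi/2$, there is $j$ with $|\langle g_{j,s},\phi\rangle|\ge\xi$.
By \eqref{eq:E} and \eqref{eq:smooth}, $\|\cS^*g_{j,s}-g_{j,s}\|\le\xi/4$. As $\|\phi\|\le2$, we get $|\langle g_{j,s},\cS\phi\rangle|\ge\xi/2$.
Hence $\|\cS\phi\|\ge\xi/2$, and the normalization of $\cS\phi$ has Gaussian fidelity at least $\tau$ and energy at most $20E/\xi^2$.
With probability at least $\frac12$ the run succeeds, and then
\[
|\langle f,r\rangle|=|\langle g,\phi\rangle|\ge|\langle g',\cS\phi\rangle|\ge\sqrt\eta\,\xi/2\ge\sigma .
\]
In this case $\|\cS^*g'\|\ge\sigma/2$, so $g$ passes the energy test by \eqref{eq:smooth}.
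Now \eqref{eq:ideal} holds with $c_*=1$ and $\zeta_*=\langle f,r\rangle/\lambda$.

\emph{The actual step.} With probability at least a constant times $\delta^3$, we have $|c-c_*|\le2\delta$ and $|\zeta-\zeta_*|\le2\delta$.
Since $\psi\ge0$, passing to the modulus of a function does not increase its distance from $\psi$.
Using \eqref{eq:ideal}, $\|r\|\le2$, $\|\lambda h\|\le3$ and $\lambda\le2$, we arrive at
\[
\|r_{h'}\|\le\|r\|-\sigma^2/4+6\delta+4\delta+5\delta=\|r\|-\sigma^2/8 .\qedhere
\]
\end{proof}

\section{Discussion and Extension}\label{sec:disc}

Theorem~\ref{thm:main} includes the mixtures behind the lower bounds of \cite{DKS17,BRST,GVV}.
There is no conflict with those results, and no consequence for lattice cryptography,
since we do not provide a way to prepare $\sqrt p$ from classical samples.
The theorem shows that coherent access reduces the exponent from at least linear to polylogarithmic in $k/\eps$, for the entire class.

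Theorem~\ref{thm:weak} is likewise compatible with the hardness result in \cite{ACCLM}, because it does not approximate the optimal fidelity.
For greedy approximation a weak guarantee is enough.
In particular, we obtain the following result on superpositions, an instance of the boosting principle of \cite{AD}.

\begin{cor}\label{cor:extent}
Let $\psi=\sum_jc_jf_j$ be a unit vector, where $f_j\in\cG$, $\cE(f_j)\le E_0$ and $\sum_j|c_j|\le k$. Let $0<\eps\le\frac12$.
From copies of $\psi$, in time $(kE_0/\eps)^{O(\log^6(2k/\eps))}$, one can find with probability at least $0.9$
a linear combination of Gaussian states whose normalization is within trace distance $\eps$ of $\psi$.
\end{cor}

\begin{proof}
We have $\cE(\psi)\le k^2E_0$ and $\fid(\psi)\ge k^{-2}$.
Repeat Section~\ref{sec:mix} with $E=32E_0/\xi^2$, using part (i) of Theorem~\ref{thm:weak} and the corresponding time bound.
We do not take the modulus in the definition of $g_0$, and we fix the unobservable phase of $\psi$ by $\langle g_0,\psi\rangle>0$.
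Always take $s=0$, and replace \eqref{eq:rec} by $h_l=c_lh_{l-1}+\zeta_lg_l$.
Then $h$ is a combination of Gaussian states with coefficients of modulus at most $2$, so Lemma~\ref{lem:resid} holds without a multiplier.

Only Lemma~\ref{lem:detect} needs a substitute. If $\|r_h\|\ge\eps$ and $\mathrm{Re}\langle r_h,\lambda h\rangle\ge-\xi$, then
\[
\mathrm{Re}\langle r_h,\psi\rangle=\|r_h\|^2+\mathrm{Re}\langle r_h,\lambda h\rangle\ge\eps^2-\xi\ge k\xi .
\]
Hence $|\langle f_j,r_h\rangle|\ge\xi$ for some $j$. The rest of the argument is unchanged.
\end{proof}

Two limitations remain. The estimator in Theorem~\ref{thm:main} is improper, as $q$ is in general not a mixture of $k$ Gaussians.
Further, both the time and the number of samples are quasi-polynomial.
We have not optimized the exponent $6$, and we do not know whether polynomial time is possible.

\appendix
\section{Discretization}

Here we justify the cost model of Subsection~\ref{ssec:model}.
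Let $M$ be a power of $4$ and $\varrho:=\sqrt{2\pi/M}$. A mode is encoded in $\log_2M$ qubits by
\[
(\mathcal Cf)_j:=\varrho^{-1/2}\int_{j\varrho}^{(j+1)\varrho}f,\qquad -M/2\le j<M/2 .
\]
Several modes are encoded by the tensor product, again denoted by $\mathcal C$.
The operator $\mathcal C^*\mathcal C$ is the projection onto step functions on the grid. The inequalities of Poincar\'e and Chebyshev give
\begin{equation}\label{eq:step}
\|f-\mathcal C^*\mathcal Cf\|=O\big(\sqrt{\cE(f)/M}\big).
\end{equation}
For $\psi=\sqrt p$, the usual discrete quantum sample has the entries $\sqrt{p(\text{cell})}=\|\psi\|_{L^2(\text{cell})}$.
By the triangle inequality on each cell, it differs from $\mathcal C\psi$ by at most the left side of \eqref{eq:step}.

\begin{prop}\label{prop:qubits}
Consider a circuit of cost $T$, counting also its modes and qubits, on an input of energy at most $E$. Let $0<\delta<1$.
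For a suitable $M$ with $\log M=O(T+\log(E/\delta))$, a qubit circuit of size polynomial in $T$ and $\log M$, run on the encoded input,
reproduces the law of the outcome up to $\delta$ in total variation.
\end{prop}

\begin{proof}
All estimates below hold for functions with values in a Hilbert space, so by purification we may take the input to be a vector.
Operations (a) and (b) do not increase the energy. Operation (c) increases $1+\sqrt{\cE}$ by a factor $O(1+\Lambda)$.
Hence all intermediate vectors $f$ satisfy $1+\sqrt{\cE(f)}\le W:=2^{O(T)}\sqrt E$.
For each operation $K$ we give a contraction $K_M$ on qubits and bound $\|\mathcal CKf-K_M\mathcal Cf\|$.

A multiplier $F$ is replaced by its values at the grid points, computed reversibly and applied by a controlled rotation.
The gradient bound gives an error $O(\Lambda T\varrho W)$.
The discretized vacuum can be prepared efficiently \cite{GR}. By \eqref{eq:step}, using it in place of the vacuum causes an error $O(M^{-1/2})$.

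The Fourier transform is replaced by the discrete Fourier transform. Let $\varphi_l$ be the $l$-th Hermite function.
The ladder relations and the Sobolev inequality give $(1+x^2)(|\varphi_l|+|\varphi_l'|)=O((l+1)^2)$.
Therefore $\mathcal C\varphi_l$ is within $O((l+1)^2M^{-1/2})$ of the vector of grid values of the $M\varrho$-periodization of $\varphi_l$, multiplied by $\varrho^{1/2}$.
By Poisson summation, this vector is an eigenvector of the discrete transform with the same eigenvalue $(-i)^l$ as $\varphi_l$.
Truncating the Hermite expansion at $l<L$, we obtain an error $O(L^3M^{-1/2}+WL^{-1/2})$. For $L=\lceil M^{1/7}\rceil$ this is $O(WM^{-1/14})$.

The errors add up along the circuit, since all operations are contractions.
At the end we measure the cell and output a uniformly random point in it.
This is the position measurement of the corresponding step function, so \eqref{eq:step} bounds the remaining error.
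The total error is at most $2^{O(T)}\sqrt E\,M^{-1/14}$, and the claim follows.
\end{proof}

We apply this with $\delta$ small compared with the inverse of the number of circuits that are run.
A step function on one of our grids is converted exactly to any finer one by appending qubits and elementary gates.
By \eqref{eq:step}, the quantum samples in Theorem~\ref{thm:main} therefore need to be supplied with only $O(b+\log Q)$ qubits per coordinate.

\end{document}
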